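# The approximability of the art gallery problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the art gallery problem in simple polygons has no constant-factor approximation unless P = NP. It also has no $(\log N)^{1-\varepsilon}$-approximation unless NP ⊆ BPP. Conversely, we show that it has a randomized $O(\log \mathrm{OPT})$-approximation with no general position assumption. Our lower bounds also rule out a constant-factor approximation for covering points by lines.

## 1. Introduction

We consider three problems, all with integer input in binary.

- **Art Gallery:** given a simple polygon $P$ with $N$ vertices, find the fewest points of $P$ that together see all of $P$.
- **Line Piercing:** given $N$ lines, find the fewest points of $\mathbb R^2$ that meet them all.
- **Point Line Cover:** given $N$ points in the plane, find the fewest lines that cover them.

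Robson, Spalding-Jamieson and Zheng [RSZ], and two concurrent groups (see [B+]), showed that guarding the boundary is in P when each guard is responsible for one contiguous arc. Without contiguity, guarding either the polygon or its boundary is $\exists\mathbb R$-complete [AAM, Sta]. We ask how well the unrestricted problem can be approximated.

### Previous results

Art Gallery is APX-hard [ESW, BHN], as are the two line problems [BHN, KAR, DJ]. To our knowledge, no super-constant hardness was known for any of them. Logarithmic hardness is known for polygons with holes [ESW]. Super-constant hardness was recently obtained for some hitting problems in dimension at least three with prescribed candidate sets [TAT].

The line problems have a greedy $O(\log N)$-approximation. For Art Gallery, Bonnet and Miltzow [BM], building on [EH], gave an $O(\log\mathrm{OPT})$-approximation under a general position assumption, and left its removal open. Guards restricted to the boundary admit an $O(\log\log\mathrm{OPT})$-approximation [KK].

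### New results

**Theorem 1.** Fix $\varepsilon>0$. Neither Art Gallery nor Line Piercing has a polynomial-time approximation with ratio

- (a) $O(1)$, unless P = NP;
- (b) $(\log N)^{1-\varepsilon}$, unless NP ⊆ BPP;
- (c) $c\log N/(\log\log N)^2$ for some absolute $c>0$, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$.

The same holds if only the boundary of the polygon must be seen. Point Line Cover satisfies (a), and has no $(\log N)^{1-\varepsilon}$-approximation unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}\,n})$.

**Theorem 2.** Every simple polygon with integer vertices and diameter at most $L$ can be guarded by $15\cdot\mathrm{OPT}$ points of an explicit grid of width $L^{-O(1)}$. Consequently, Art Gallery has a randomized polynomial-time $O(\log\mathrm{OPT})$-approximation.

Thus, unless NP ⊆ BPP, the optimal exponent of $\log N$ in the approximation ratio is exactly $1$. We do not close the remaining lower-order gap.

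A weak $\varepsilon$-net for a planar set $Y$ is any point set meeting every line that contains at least $\varepsilon|Y|$ points of $Y$. Our proof has the following by-product.

**Corollary 3.** For arbitrarily small $\varepsilon$, some planar sets require weak $\varepsilon$-nets for lines of size $\Omega\big(\frac1\varepsilon\cdot\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}\big)$.

The best earlier bound we know is $\Omega(\varepsilon^{-1}\log\log\varepsilon^{-1})$ [BS], following [Alo]. The upper bound is $O(\varepsilon^{-1}\log\varepsilon^{-1})$ [HW]. Hoshen and Samotij [HS] matched it for nets required to lie inside $Y$.

### Method

We encode Label Cover in a family of lattice lines and color certain points with sets of labels, in the manner of the biased long code [DGKR]. We keep a line only if its colors guarantee that every correct labeling pierces it. Only a sparse set of points receives labels, so all other points of the plane are inefficient for piercing. Random subsets of grids were used for $\varepsilon$-nets in [BS, HS].

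The main difficulty is that a piercing set may depend on the entire coloring. We handle this with a version of the pinning lemma [Mon, RT] in Section 4, and with weak regularity [FK] in Section 5. Section 6 proves Theorem 2 and is independent of the rest.

## 2. From lines to polygons

In Sections 2–5, all lines to be pierced have the form $y=a+bx$ with $a,b\in\mathbb Z$. Let $\operatorname{pierce}(\mathcal A)$ be the least number of points of $\mathbb R^2$ meeting all lines of $\mathcal A$. Define $\operatorname{pierce}^*(\mathcal A)$ likewise, allowing points at infinity. By duality, $\operatorname{pierce}^*(\mathcal A)$ is the Point Line Cover optimum for the points $(a,b)$.

The next lemma is the spike-box construction of [BHN].

**Lemma 4.** From a nonempty set $\mathcal A$ of lines one can compute in polynomial time a simple polygon with $3|\mathcal A|+4$ vertices that needs exactly $\operatorname{pierce}(\mathcal A)$ guards. This holds whether the whole polygon or only its boundary must be seen.

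*Proof.* Let the integer $U\ge1$ bound all $|a|,|b|$. Put $w=2U+1$ and $\eta=1/(10U(2w+1))$. Take the box $|x|\le w$, $|y|\le U(w+1)+1$. It contains all intersection points, and the lines cross its right side at distinct integer heights.

For each line $\ell$, attach a triangular spike with apex $(w+1,\ell(w+1))$ and base $\{w\}\times[\ell(w)-\eta,\ell(w)+\eta]$. The spikes are disjoint. Extend the cone at the apex to $x=-w$. The extended cone lies in the polygon, within vertical distance $1/(10U)$ of $\ell$. So a point of $\ell$ in the box sees both the box and this spike, and $\operatorname{pierce}(\mathcal A)$ guards suffice.

Conversely, a guard $(x,y)$ that sees an apex lies in its cone. Hence no two lines whose apexes it sees are parallel. For three such lines, the integer determinant with rows $(1,a_i,b_i)$ equals the one with rows $(1,a_i+b_ix-y,b_i)$. Its absolute value is at most $6U/(10U)<1$, so it vanishes. All lines served by one guard therefore have a common point.

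Finally, scale the polygon to integer coordinates. ∎

## 3. Encoding Label Cover by lines

### 3.1 Label Cover

An instance $\Phi$ is a bipartite multigraph with $m$ edges, an alphabet $\Sigma$ with $|\Sigma|\ge2$, and a relation $\pi_e\subseteq\Sigma^2$ for each edge $e$. Its value $\operatorname{val}(\Phi)$ is the largest fraction of relations satisfied by a labeling of the vertices.

**Fact 5.** A 3SAT formula of size $s$ can be reduced to an instance of value $1$ if it is satisfiable, and of value at most $(10k)^{-4}$ otherwise. The time is polynomial in the bounds on $m$ and $|\Sigma|$, which can be either of the following:

- (i) $m=s^{O(\log k)}$ and $|\Sigma|=k^{O(1)}$, for any $k\ge2$;
- (ii) $m=s^{O(1)}$ and $\log|\Sigma|=O((\log s)^\alpha)$, for $k\le\log s$ and any fixed $\alpha>0$.

Part (i) is the PCP theorem with parallel repetition [Raz]. For (ii), Moshkovitz and Raz [MR] give projection games of soundness $\rho$, size $\operatorname{poly}(s/\rho)$, and $\log|\Sigma|\le\operatorname{poly}(1/\rho)$. Dinur and Steurer [DS] show that $r$ repetitions reduce the soundness to $(4\rho)^{r/4}$. Take $1/\rho$ to be a small power of $\log s$, and $r$ a large constant.

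We may assume that both sides have $n$ vertices and that the maximum degree $\Delta$ satisfies $m\ge n\Delta/2$. To arrange this, replace each vertex $u$ by $\deg u$ copies. Replace each edge $uv$ by $m^2$ edges indexed by $(i,j)\in[m]^2$, joining copy $i\bmod\deg u$ to copy $j\bmod\deg v$. The result has $m$ vertices per side, $m^3$ edges, and degrees at most $2m^2$. The value is unchanged: given a new labeling, let each $u$ take the label of copy $i\bmod\deg u$ for an independent uniform $i\in[m]$.

### 3.2 The lines

Identify each side with $[n]$. Put $\hat v=v+2n^2v^2$, and choose a prime $p$ with $6n^5<p<12n^5$. Let $B$ be a positive integer, chosen later, and let $A=2kpB$.

For each edge $e=uv$, the family $\mathcal L$ contains the $AB$ lines $y=a+bx$ with
$$0\le a<Ap,\qquad 0\le b<Bp,\qquad a\equiv u,\quad a+b\equiv\hat v\pmod p .$$
Each member remembers its edge. Thus $|\mathcal L|=mAB$, and a geometric line occurs at most $\Delta$ times.

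The *left columns* are $x=jp$ and the *right columns* are $x=jp+1$, for $0\le j<2k$. Consider an integer point in a column with $0\le y<2Ap$. It *belongs to* the left vertex $u$ if the column is left and $y\equiv u\pmod p$. It belongs to the right vertex $v$ if the column is right and $y\equiv\hat v\pmod p$.

Let $D$ be the set of points that belong to some vertex. A line for $uv$ contains exactly $4k$ points of $D$: $2k$ belong to $u$ and $2k$ belong to $v$. Also,
$$|D|=8knA,\qquad \Delta|D|/|\mathcal L|\le16k/B.\tag{1}$$

**Lemma 6.** A point of $\mathbb R^2$ lies on at most a $32k/|D|$ fraction of $\mathcal L$. A point at infinity lies on at most a $64k^2p/|D|$ fraction.

*Proof.* Take three points $(u_i,\hat v_i)$ with distinct $u_i$ and distinct $v_i$. Their collinearity determinant is $d_1+2n^2d_2$, where
$$d_j=(u_2-u_1)(v_3^j-v_1^j)-(u_3-u_1)(v_2^j-v_1^j).$$
It has absolute value less than $p$, and $|d_1|<2n^2$. So it vanishes modulo $p$ only if $d_1=d_2=0$. But $d_1=0$ gives $d_2=(u_2-u_1)(v_3-v_1)(v_3-v_2)\ne0$. Hence every line of $\mathbb F_p^2$, axis-parallel or not, contains $(u,\hat v)$ for at most $2\Delta$ edges $uv$.

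The integer pairs $(a,b)$ in the given ranges whose lines pass through a fixed point form an arithmetic progression with primitive step. It has at most $Bp$ terms for a finite point, and at most $Ap$ for a point at infinity. Any $p$ consecutive terms give distinct collinear points $(a,a+b)$ in $\mathbb F_p^2$. The point therefore lies on at most $2\Delta B$, respectively $2\Delta A$, members. Now apply (1). ∎

### 3.3 Colors

Let $\gamma$ be the least integer power of $2$ that is at least $\frac2k\ln(2|\Sigma|^2)$. In all applications $\gamma\le1$. Let $\mu$ be the law of a random $S\subseteq\Sigma$ containing each label independently with probability $\gamma$.

The set of *colors* is $\mathcal C=\{\bot\}\cup2^\Sigma$. For a parameter $q$, define a distribution on colors by $\nu(\bot)=1-q$ and $\nu(S)=q\mu(S)$. A point is *present* if its color is not $\bot$.

Let $\ell\in\mathcal L$ have edge $e$.

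- A set $T\subseteq\ell\cap D$ is *balanced* if it has $k$ left and $k$ right points.
- Sets $(S_z)_{z\in T}$ *cover* $\ell$ if, for every $(\alpha,\beta)\in\pi_e$, some left $z\in T$ has $\alpha\in S_z$ or some right $z\in T$ has $\beta\in S_z$.
- Under a coloring, $\ell$ is *active* if it has a balanced set of present points whose colors cover it.

These definitions give the following at once.

**Completeness.** If a labeling satisfies every edge, then all active lines are pierced by the present points whose color contains the label of their vertex.

The next lemma is the only place where we use the soundness of $\Phi$.

**Lemma 7.** Suppose $\operatorname{val}(\Phi)\le(10k)^{-4}$. For each $z\in D$, let $g_z$ be a function on $2^\Sigma$ with $0\le g_z\le\mu$. Call $z$ *bad* if $\sum_Sg_z(S)<1/2$. Then all but a $1/10$ fraction of the lines $\ell\in\mathcal L$ have the following property. If $\ell$ has at most $k$ bad points, then some balanced $T\subseteq\ell$ satisfies
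$$\sum_{(S_z)_{z\in T}\text{ covering }\ell}\ \prod_{z\in T}g_z(S_z)\ge2^{-2k-1}.$$

*Proof.* For $z$ not bad, normalize $g_z$ to a probability distribution $\mu_z\le2\mu$, and define the list
$$\Lambda(z)=\{\alpha:\Pr_{S\sim\mu_z}[\alpha\in S]<\gamma/2\}.$$
All other points of the plane get empty lists. Put $\lambda=\gamma|\Lambda(z)|$. Under $\mu$, the variable $Y=|S\cap\Lambda(z)|$ has mean $\lambda$ and variance at most $\lambda$. Hence
$$(\lambda/2)^2\le\mathbb E_{\mu_z}(Y-\lambda)^2\le2\lambda .$$
This gives $|\Lambda(z)|\le8/\gamma\le2k$.

Call a line with edge $e$ *exceptional* if $\Lambda(z)\times\Lambda(z')$ meets $\pi_e$ for some left $z$ and right $z'$ on it. Fix a left column $t$ and a right column $t'$. Every line for $uv$ can be written as
$$\ell(x)=\ell_0(x)+u(t'-x)+\hat v(x-t),$$
where both coefficients of $\ell_0$ are divisible by $p$. The intercept of $\ell_0$ lies in $(-Ap,2Ap)$ and its slope in $(-Bp,2Bp)$. So there are at most $9AB$ choices of $\ell_0$.

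For fixed $\ell_0$, the value $\ell(t)$ depends only on $u$, and $\ell(t')$ depends only on $v$. This assigns a list of size at most $2k$ to every vertex. Choosing labels at random from these lists shows that at most $(2k)^2\operatorname{val}(\Phi)\,m$ edges have a satisfying pair in their lists. Summing over $\ell_0,t,t'$, the fraction of exceptional lines is at most $9(2k)^4\operatorname{val}(\Phi)<1/10$.

Now let $\ell$ be non-exceptional with at most $k$ bad points. Choose a balanced $T$ with no bad points, and sample $S_z\sim\mu_z$ independently. For each $(\alpha,\beta)\in\pi_e$, either $\alpha$ is in none of the left lists or $\beta$ is in none of the right lists. This pair is therefore uncovered with probability at most $(1-\gamma/2)^k\le1/(2|\Sigma|^2)$. So the sets cover $\ell$ with probability at least $1/2$. Since $g_z\ge\mu_z/2$ on $T$, the lemma follows. ∎

In Sections 4 and 5, $\delta=10^{-4}$.

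## 4. The randomized reduction

Let $\kappa=32k$ when working with $\operatorname{pierce}$, and $\kappa=64k^2p$ when working with $\operatorname{pierce}^*$. Let $q$ be the largest power of $2$ that is at most $1/\kappa$. Put $B=m|\Sigma|q^{-Ck}$ for a large absolute integer constant $C$. Then
$$|\mathcal L|,\ |D|\le(m|\Sigma|)^{O(1)}q^{-O(k)}.\tag{2}$$

Give the points $z\in D$ independent colors $\chi_z\sim\nu$, and output the active lines. This takes time polynomial in the bound (2).

Let $X=X(\chi)$ be a minimum piercing set of the active lines. We may take $X\subseteq Z$, where $Z$ consists of $D$ and all permitted intersection points of distinct lines of $\mathcal L$.

**Proposition 8.** If $\operatorname{val}(\Phi)=1$, then $\mathbb E|X|\le\gamma q|D|$. If $\operatorname{val}(\Phi)\le(10k)^{-4}$, then $\mathbb E|X|>\delta q|D|$.

*Proof.* The first claim follows from completeness. For the second, suppose that $\mathbb E|X|\le\delta q|D|$.

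We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy, in nats. Applying $\mathbb E_Pf\le\mathrm{KL}(P\|Q)+\ln\mathbb E_Qe^f$ to $f=\pm\mathbf 1_F$ gives, for every event $F$,
$$(1-1/e)\,Q(F)-\mathrm{KL}(P\|Q)\ \le\ P(F)\ \le\ 2Q(F)+\mathrm{KL}(P\|Q).\tag{3}$$

The *state* $\sigma_w$ of $w\in Z$ records whether $w\in X$ and, if $w\in D$, its color. Write $\sigma_J=(\sigma_w)_{w\in J}$. By concavity of binary entropy and $\mathbb E|X|\le|D|$,
$$H_*:=\sum_{w\in Z}H(\sigma_w)\le|D|\,(|\Sigma|+2+\ln|Z|).$$

**Step 1: revealing a few states removes correlations along lines.** Put $\tau=\delta q/2$. Let $R\subseteq D$ contain each point independently with probability $\theta$, independently of $\chi$. The polynomial $\varphi(\theta)=\sum_w\mathbb E_RH(\sigma_w\mid\sigma_R)$ takes values in $[0,H_*]$, and
$$-\varphi'(\theta)=\sum_{w\in Z}\sum_{z\in D}\mathbb E_R\,I(\sigma_w;\sigma_z\mid\sigma_{R\setminus z}).$$
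By the mean value theorem, we can fix $\theta\in[\tau,2\tau]$ for which this sum is at most $H_*/\tau$.

For $J\subseteq D\setminus\{z\}$ we have
$$\mathbb E_R\,I(\sigma_w;\sigma_z\mid\sigma_{R\cup J})\le\tau^{-|J|}\,\mathbb E_R\,I(\sigma_w;\sigma_z\mid\sigma_{R\setminus z}).\tag{4}$$
Indeed, the left integrand vanishes when $z\in R$, and $(R\setminus z)\cup J$ is distributed as $R\setminus z$ conditioned on $J\subseteq R$.

Let $\omega=(R,\sigma_R)$. A subscript $\omega$ denotes conditioning on its value. Define
$$\operatorname{err}(\omega,\ell)=\sum_{w\in\ell\cap Z}\ \sum_{z\in(\ell\cap D)\setminus\{w\}}\ \sum_{J\subseteq(\ell\cap D)\setminus\{w,z\}}I_\omega(\sigma_w;\sigma_z\mid\sigma_J).$$
Two distinct points lie on at most $\Delta$ common members of $\mathcal L$. So, for uniform $\ell\in\mathcal L$, inequalities (4) and (1) give
$$\mathbb E\operatorname{err}\le\frac{\Delta(2/\tau)^{4k}H_*}{|\mathcal L|}\le\frac{16k(2/\tau)^{4k}(|\Sigma|+2+\ln|Z|)}{B}<\frac{(q/2)^{2k}}{20}.\tag{5}$$
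The last inequality holds for large $C$, because $q\le1/32$ and $|Z|\le|D|+|\mathcal L|^2\le B^{O(1)}$.

**Step 2: revealing these states barely changes most colors.** Put
$$x_w=P_\omega(w\in X),\qquad d_z=\mathrm{KL}\big(P_\omega(\chi_z=\cdot)\,\big\|\,\nu\big).$$
The colors are independent, so for fixed $R$,
$$\mathbb E\sum_{z\in D\setminus R}d_z=\sum_{z\in D\setminus R}I(\chi_z;\sigma_R)\le I(\chi_{D\setminus R};\sigma_R)=I(\chi_{D\setminus R};X\cap R\mid\chi_R)\le|R|.$$

Define
$$g_z(S)=\min\{\mu(S),\ P_\omega(\chi_z=S,\ z\notin X)/q\}.$$
Apply the lower bound in (3) to the set of colors $S\ne\bot$ with $P_\omega(\chi_z=S)<\nu(S)$. It shows that their total deficit is at most $q/e+d_z$. Therefore
$$\sum_Sg_z(S)\ge1-1/e-(d_z+x_z)/q .$$
So a bad point, in the sense of Lemma 7, has $d_z+x_z>q/8$. Counting all of $R$ as bad, the expected number of bad points is at most
$$2\tau|D|+(8/q)(2\tau|D|+\delta q|D|)\le17\delta|D|.$$

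By Lemma 6, a random line has at most $544\delta k$ bad points in expectation. The same lemma gives $\mathbb E\sum_{w\in\ell\cap Z}x_w\le\delta q\kappa\le\delta$. By Markov's inequality and Lemma 7, with probability at least $1/2$ over $(\omega,\ell)$, both of the following hold:

- $\sum_{w\in\ell\cap Z}x_w\le1/4$;
- $\ell$ has a balanced set $T$ satisfying the conclusion of Lemma 7.

**Step 3: such a line has large error.** Fix such $\omega,\ell,T$. Let $F$ be the event that all points of $T$ are present, lie outside $X$, and have colors covering $\ell$. Let $Q$ be the product of the $P_\omega$-marginals of $\sigma_z$ for $z\in T$. Then $Q(F)\ge(q/2)^{2k}/2$.

Write $T=\{z_1,\dots,z_{2k}\}$. By the chain rule,
$$\mathrm{KL}\big(P_\omega(\sigma_T=\cdot)\,\|\,Q\big)=\sum_{j<i}I_\omega(\sigma_{z_i};\sigma_{z_j}\mid\sigma_{z_1},\dots,\sigma_{z_{j-1}})\le\operatorname{err}.$$
Likewise, $\sum_{w\in(\ell\cap Z)\setminus T}I_\omega(\sigma_w;\sigma_T)\le\operatorname{err}$. The lower bound in (3) now gives
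$$P_\omega(F)\ge0.6\,Q(F)-\operatorname{err}.$$

On $F$ the line $\ell$ is active, so $X$ contains a point of $\ell\setminus T$. Apply the upper bound in (3) to the joint law of $(\sigma_w,\sigma_T)$ and the product of its two marginals:
$$P_\omega(F)\le\sum_{w\in(\ell\cap Z)\setminus T}P_\omega(F,\ w\in X)\le\sum_{w\in(\ell\cap Z)\setminus T}\big(2x_wP_\omega(F)+I_\omega(\sigma_w;\sigma_T)\big)\le\tfrac12P_\omega(F)+\operatorname{err}.$$
Together these give $\operatorname{err}\ge Q(F)/5\ge(q/2)^{2k}/10$. This happens with probability at least $1/2$, contradicting (5). ∎

### Proof of the quantitative parts of Theorem 1

The present points pierce all active lines, so $\mathbb E|X|^2\le2(q|D|)^2$. If the formula is unsatisfiable, the Paley–Zygmund inequality gives
$$\Pr\big[|X|\ge\delta q|D|/2\big]\ge\delta^2/8 .$$
If it is satisfiable, Markov's inequality gives
$$\Pr\big[|X|>16\gamma q|D|/\delta^2\big]\le\delta^2/16 .$$
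Hence an algorithm with ratio below $\delta^3/(32\gamma)=\Omega(k/\log|\Sigma|)$ decides 3SAT with bounded error, using constantly many independent trials. Lemma 4 transfers this to polygons. It remains to choose the parameters, bounding $N$ by (2).

*Part (b).* Use Fact 5(ii) with $\alpha=\varepsilon/2$ and $k=\lceil\log s/\log\log s\rceil$. Then $N\le s^{O(1)}$, and the gap is at least $(\log s)^{1-\varepsilon/2-o(1)}$.

*Part (c).* Use Fact 5(i) with $k=\lceil\log s\rceil$. Then $N\le s^{O(\log\log s)}$, and the gap is $\Omega(\log s/\log\log s)=\Omega(\log N/(\log\log N)^2)$.

*Point Line Cover.* Use $\operatorname{pierce}^*$ and Fact 5(i) with $k=\lceil(\log s)^{2/\varepsilon}\rceil$. Then $\log N=O(k\log s\log k)\le k^{1+\varepsilon/2+o(1)}$, and the gap is $k^{1-o(1)}$. ∎

### Proof of Corollary 3

Let $\Phi$ be a single edge with the empty relation and $|\Sigma|=2$. Let $k$ be large, and let $Y$ be the set of present points. Since $\mathbb E|Y|=q|D|$, Proposition 8 gives a coloring with $|X|>\delta|Y|$.

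Put $\varepsilon=2k/|Y|$. Every active line contains at least $\varepsilon|Y|$ points of $Y$, so every weak $\varepsilon$-net has more than $2\delta k/\varepsilon$ points. Moreover $1/\varepsilon\le|D|\le k^{O(k)}$. The upper bound of [HW] forces $\varepsilon\to0$ as $k\to\infty$. ∎

## 5. The deterministic reduction

We now prove Theorem 1(a). Fix a large constant $k$ and use Fact 5(i). Then $\Sigma$ has constant size and $\gamma=O(\log k/k)$. Put
$$K=4k,\qquad q=1/(32k),\qquad c_0=(q/2)^{2k}/16 .$$
Choose constants $B>16k/c_0$ and $\eta>0$ such that $K|\mathcal C|^K\eta\le c_0$ and $|\mathcal C|\eta\le\gamma\delta q$.

For $f:[M]^{K-1}\to\mathbb R$, define the cut norm $\|f\|_\square=\sup|\mathbb E[f\prod_ju_j]|$. The supremum is over $[0,1]$-valued functions $u_j$, where $u_j$ does not depend on coordinate $j$. It is attained by $\{0,1\}$-valued functions, and then the support of $\prod_j u_j$ is called a *cylinder intersection*.

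**Lemma 9.** There is a constant $M_0$ such that, for each multiple $M$ of $M_0$, one can compute in time $\operatorname{poly}(M)$ a coloring $\chi:[M]^{K-1}\to\mathcal C$ with these properties.

1. Each color $c$ has density within $\eta$ of $\nu(c)$.
2. For every $\{0,1\}$-valued $f$ supported on color $c$, there is $g$ with $0\le g\le\nu(c)$ and $\|f-g\|_\square\le\eta$.

*Proof.* First let $M=M_0$. There are $2^{O(M^{K-2})}$ Boolean combinations $Y$ of at most $4/\eta^2$ cylinder intersections. Color the $M^{K-1}$ points independently according to $\nu$. For large $M_0$, Hoeffding's inequality and a union bound give a coloring with
$$\big|\mathbb E[(\mathbf 1_{\chi=c}-\nu(c))\mathbf 1_Y]\big|\le\eta/2$$
for all such $Y$ and all $c$. This implies property 1.

Given $f$, start with the trivial partition $\mathcal B$. While $\|f-\mathbb E(f\mid\mathcal B)\|_\square>\eta/2$, refine $\mathcal B$ by a cylinder intersection witnessing this. Each step increases $\|\mathbb E(f\mid\mathcal B)\|_2^2$ by more than $\eta^2/4$, so there are at most $4/\eta^2$ steps.

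Let $g=\min\{\mathbb E(f\mid\mathcal B),\nu(c)\}$ and $Y=\{\mathbb E(f\mid\mathcal B)>\nu(c)\}$. Then
$$\|\mathbb E(f\mid\mathcal B)-g\|_1=\mathbb E[(f-\nu(c))\mathbf 1_Y]\le\eta/2,$$
which proves property 2.

For larger $M$, tile $[M]^{K-1}$ with this constant-size coloring and argue in each tile. ∎

**Construction.** Let $M$ be the least multiple of $M_0$ with $M\ge|\mathcal L|$. Let $t_1,\dots,t_K$ be the columns, and put $\xi_j=W^{2^j}$. Here $W$ is an integer larger than the absolute values of all coefficients of the polynomials in $\xi$ that occur below. A value polynomial in $M$ suffices. The monomials $1$, $\xi_j$ and $\xi_i\xi_j$ $(i<j)$ are distinct powers of $W$, so we may compare their coefficients.

Let $\widetilde{\mathcal L}$ consist of the lines
$$\ell_h(x)=\ell(x)+\sum_jh_j\xi_j(x-t_j),\qquad \ell\in\mathcal L,\ h\in[M]^K .$$
Write $h_{-i}$ for $h$ with coordinate $i$ deleted. For $z=(t_i,y)\in D$, identify the pair $(z,h_{-i})$ with the point
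$$\Big(t_i,\ y+\sum_{j\ne i}h_j\xi_j(t_i-t_j)\Big).$$
These points are distinct and form a set $\widetilde D$ of size $|D|M^{K-1}$. If $\ell$ meets column $i$ in $z$, then $\ell_h$ meets it in $(z,h_{-i})$.

Give $(z,h_{-i})$ the color $\chi(h_{-i})$ and the vertex of $z$. Output the active lines of $\widetilde{\mathcal L}$, defined as before. This takes polynomial time. If $\operatorname{val}(\Phi)=1$, completeness gives a piercing set of at most $2\gamma q|\widetilde D|$ finite points.

**Lemma 10.** A point outside $\widetilde D$, possibly at infinity, lies on at most $\Delta M$ members of $\widetilde{\mathcal L}$.

*Proof.* Regard lines as vectors (intercept, slope), and let $v_j=(-t_j,1)$. The lines through the given point are collinear as vectors. The direction of this collinear set is not that of any $v_j$, since otherwise the point would lie in column $j$ and hence in $\widetilde D$.

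If all these members have the same $h$, there are at most $|\mathcal L|\le M$ of them. Otherwise, fix two whose difference is $f+\sum d_j\xi_jv_j$ with $d\ne0$, where $f$ is the difference of their lines in $\mathcal L$. Let any other member differ from the first by $f'+\sum d'_j\xi_jv_j$. The determinant of these two differences vanishes.

The coefficients of $\xi_i\xi_j$ give $d'=\lambda d$ for some $\lambda$. Put $r=f'-\lambda f$. The remaining coefficients give $d_j\det(v_j,r)=0$ for all $j$, and $\det(f,r)=0$. If $r\ne0$, the first difference is parallel to some $v_j$, which we excluded. So $r=0$, and $\lambda$ determines the line. There are at most $M$ possible values of $\lambda$, and each line occurs at most $\Delta$ times. ∎

**Soundness.** Suppose $\operatorname{val}(\Phi)\le(10k)^{-4}$. Let $X$ be any set of at most $\delta q|\widetilde D|$ points, possibly at infinity. We find an active line that $X$ misses.

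For $z\in D$ and $c\in\mathcal C$, let $f_{z,c}(h')$ indicate that $(z,h')$ has color $c$ and is not in $X$. Let $g_{z,c}$ be the function supplied by Lemma 9. Put $d_z=\sum_c(\nu(c)-g_{z,c})\ge0$. Its average over $z$ and $h'$ is at most $\delta q+|\mathcal C|\eta\le2\delta q$.

Choose $\ell\in\mathcal L$ and $h\in[M]^K$ uniformly, and let $z_i$ be the point of $\ell$ in column $i$. All functions attached to column $i$ are evaluated at $h_{-i}$. For each $h$, apply Lemma 7 to $g_z(S)=g_{z,S}/q$. A bad point has $d_z>q/2$. By Lemma 6, the expected number of bad points on $\ell$ is at most $128\delta k$, and $\mathbb E\sum_id_{z_i}\le2\delta$.

So with probability at least $1/2$, Lemma 7 supplies a set $T$ and also $\sum_id_{z_i}\le1/2$. In that case, summing freely over the colors outside $T$ gives
$$\sum_{c\in\mathcal C^K\text{ making }\ell\text{ active}}\ \prod_ig_{z_i,c_i}\ \ge\ q^{2k}2^{-2k-1}\prod_{z_i\notin T}(1-d_{z_i})\ \ge\ 4c_0 .$$
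The left side therefore has expectation at least $2c_0$.

For fixed $\ell$ and $c$, replace the factors $g_{z_i,c_i}$ by $f_{z_i,c_i}$ one at a time. Each replacement changes the average over $h$ by at most $\eta$. Indeed, after fixing $h_i$, the cut norm applies because the $j$-th factor does not depend on $h_j$. The total change is at most $K|\mathcal C|^K\eta\le c_0$.

Thus at least $c_0|\widetilde{\mathcal L}|$ members are active and avoid $X\cap\widetilde D$. By Lemma 10 and (1), the number of members met by $X\setminus\widetilde D$ is at most
$$|\widetilde D|\,\Delta M\le(16k/B)|\widetilde{\mathcal L}|<c_0|\widetilde{\mathcal L}| .$$
So $X$ misses an active line.

We obtain an NP-hard gap of $\delta/(2\gamma)=\Omega(k/\log k)$ for both $\operatorname{pierce}$ and $\operatorname{pierce}^*$. Since $k$ is arbitrary, Lemma 4 completes the proof of Theorem 1. ∎

## 6. The upper bound

Efrat and Har-Peled [EH] (see also [BM]) give a randomized algorithm with the following guarantee. If a simple polygon can be guarded by $t$ points of a given square grid, it finds a guard set of size $O(t\log t)$. Its expected time is polynomial in the input length and in the logarithm of the ratio of the diameter to the grid width. So it suffices to prove the first sentence of Theorem 2.

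As in [BM], we replace each guard by a few grid points. These may fail to see a point that the original guard saw through a very narrow cone. We handle such a point by moving it so that the narrow cones degenerate completely. Some guard must then see it through a wide cone.

Take $L\ge100$ to be an integer. An *extension* is a line through two vertices of $P$. A *node* is the intersection point of two extensions, so every vertex is a node. A *cell* is a component of $P$ minus all extensions. For a vertex $r$, let $u_r(y)=(r-y)/|r-y|$. Integrality gives three bounds.

- **(E1)** Nonparallel extensions meet at an angle whose sine is at least $L^{-2}$. Distinct parallel extensions are at least $1/L$ apart.
- **(E2)** A node is at distance at least $L^{-3}$ from every extension not containing it.
- **(E3)** For a non-vertex $y\in P$ and distinct vertices $r,r'$, we have $|\det(u_r(y),u_{r'}(y))|\ge L^{-2}\operatorname{dist}(y,\text{line }rr')$.

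We also use $|u_r(y)-u_r(y')|\le2|y-y'|/|y-r|$. Set $\beta_0=L^{-10}$ and $\beta_{i+1}=\beta_i^{10}$.

**Lemma 11.** For each point $y$ in a cell $C$, there are $\beta\in\{\beta_0,\beta_1,\beta_4,\beta_6\}$ and a convergent sequence $y_j\in C$ such that:

1. for every vertex $r$, the limit $u_r^*=\lim u_r(y_j)$ exists and $|u_r^*-u_r(y)|\le\beta^4$;
2. every $|\det(u_r^*,u_{r'}^*)|$ is either $0$ or at least $\beta$.

*Proof.* First suppose $y$ is within $\beta_2$ of a vertex $r_0$. By (E2), inside the disc of radius $L^{-3}$ about $r_0$ the cell is an open sector with apex $r_0$. We let $y_j\to r_0$ inside this sector. For $r\ne r_0$, the limit $u_r^*=u_r(r_0)$ is parallel to an extension and is within $2\beta_2$ of $u_r(y)$.

- If $|\det(u_{r_0}(y),u_r(r_0))|\ge\beta_1$ for all $r\ne r_0$, approach along the segment $yr_0$ and take $\beta=\beta_1$.
- Otherwise, the direction of $y-r_0$ is within angle $2\beta_1$ of a side of the sector. Let the direction of approach tend to that side, and take $\beta=\beta_0$.

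In both cases, property 2 follows using (E1).

Now suppose $y$ is farther than $\beta_2$ from every vertex. We approach a point $y^*$ along the segment $yy^*$. Each $u_r$ then changes by at most $2|y-y^*|/\beta_2$. Use the first of the following cases that applies.

- If $y$ is within $\beta_3$ of a node, let $y^*$ be that node and take $\beta=\beta_0$. Extensions not through $y^*$ are at distance at least $L^{-3}$ from it.
- If $y$ is within $\beta_5$ of an extension, let $y^*$ be its projection onto that extension and take $\beta=\beta_4$. Every node is at distance at least $\beta_3/2$ from $y^*$. By (E1), every other extension is at distance at least $\beta_3/(2L^2)$.
- Otherwise, let $y^*=y$ and take $\beta=\beta_6$.

In each case the segment meets no extension before $y^*$, so it stays in $C$. Property 2 follows from (E3). ∎

Fix a triangulation of $P$ on its vertices. A vertex of $P$ that lies in one of its triangles is a corner of that triangle.

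**Lemma 12.** Let $T$ be a triangle of the triangulation, and let $C$ be a cell containing a point that sees no corner of $T$. There is a finite set of vertex pairs $(r_1,r_2)$, called *windows*, such that the following holds for every $y\in C$. Write $V(y)$ for the closed cone at $y$ spanned by a window.

1. The part of $T$ seen by $y$ is the union of the sets $T\cap V(y)$ over all windows.
2. Both bounding rays of $V(y)$ meet $T$, and they do so only strictly beyond $r_1$ and $r_2$.
3. $T\cap V(y)$ is disjoint from the line $r_1r_2$ and is at distance at least $1/L$ from $y$.

*Proof.* The rays from $y$ through its visible vertices divide the plane into cones $V_i$. The visibility region of $y$ is the union of the closed triangles $F_i$ cut from the cones $V_i$ by edges $e_i$ of $P$. Each $F_i$ contains the segments from $y$ to its two defining vertices. No two vertices become collinear with $y$ inside $C$, so this combinatorial structure is constant on $C$. In particular, no point of $C$ sees a corner of $T$ or lies in $T$.

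Suppose $T$ meets $F_i$. Then $T\cap V_i\subseteq F_i$. Otherwise a segment in $T$ would cross $e_i$ at a visible point. That point is not a vertex of $P$, so the segment would leave $P$.

Thus $V_i$ contains no corner of $T$. The extreme points of $T\cap V_i$ are therefore transversal crossings of sides of $T$ with the two rays. It follows that the interiors of $T$ and $F_i$ meet, and that both rays meet $T$. So the condition "$T$ meets $F_i$" is both open and closed in $y$, and hence constant on $C$.

For each maximal run of consecutive triangles $F_i$ that meet $T$, let its two outermost defining vertices be a window. All rays in the run meet $T$, so its total angle is less than $\pi$. This proves property 1. Each of the segments $yr_1$ and $yr_2$ lies in a neighboring triangle that misses $T$, which proves property 2.

The set $T\cap V(y)$ is the convex hull of its points on the two rays, so it lies strictly beyond the line $r_1r_2$. Hence $T$ is disjoint from the segment $r_1r_2$, and by integrality their distance is at least $1/L$. Every segment from $y$ to $T\cap V(y)$ crosses $r_1r_2$. This proves property 3. ∎

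### Proof of Theorem 2

Let $G$ be an optimal guard set, with arbitrary real coordinates. For each $g\in G$, choose a triangle $T\ni g$. Replace $g$ by the three corners of $T$ and the twelve points
$$(1-\beta^2)g+\beta^2v,\qquad v\text{ a corner of }T,\quad\beta\in\{\beta_0,\beta_1,\beta_4,\beta_6\}.$$
Round the barycentric coordinates of these twelve points to multiples of $\beta_6^5$, staying inside $T$. This moves each point by at most $2L\beta_6^5\le\beta_6^4$. The resulting set $G'$ has at most $15|G|$ points and lies in the grid $\beta_6^5\mathbb Z^2$.

Visibility regions are closed, so it suffices to show that $G'$ sees each point $y$ of each cell $C$. Assume $y$ sees none of the added corners. Take $\beta$ and $(y_j)$ from Lemma 11. After passing to a subsequence, one guard $g\in G$, with triangle $T$, sees every $y_j$ through the same window $(r_1,r_2)$. Write $u_i^*=u_{r_i}^*$.

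We claim that $\det(u_1^*,u_2^*)\ne0$.

- If $u_1^*=u_2^*$, the cones $V(y_j)$ collapse to a ray containing $r_1$, $r_2$ and $g$. This contradicts Lemma 12(3).
- If $u_1^*=-u_2^*$, choose points of $T$ on both bounding rays and pass to limits. The segment between the two limit points contains $r_1$. So $r_1\in T$, contradicting Lemma 12(2).

Hence $|\det(u_1^*,u_2^*)|\ge\beta$.

Let $\phi_i(z)=\pm\det(u_{r_i}(y),z-r_i)$ be the signed distances to the bounding lines of $V(y)$, so that $V(y)=\{\phi_1\ge0,\ \phi_2\ge0\}$. The correct signs are the same throughout $C$.

For the cone $V(y_j)$, of angle $\theta_j$, the two corresponding distances of $g$ are nonnegative. Their sum is at least $|g-y_j|\sin\theta_j\ge(\sin\theta_j)/L$. Passing to the limit and using Lemma 11(1) gives
$$\phi_1(g),\ \phi_2(g)\ge-\beta^4L,\qquad\phi_1(g)+\phi_2(g)\ge\beta/L-2\beta^4L .$$
By symmetry, assume $\phi_2(g)\ge\beta/(3L)$.

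The angle of $V(y)$ has sine at least $\beta-2\beta^4\ge\beta/2$. A point of $T$ on its second ray therefore has $\phi_1\ge\beta/(2L)$. Since $\phi_1$ is affine, some corner $v$ of $T$ also has $\phi_1(v)\ge\beta/(2L)$. For $g'=(1-\beta^2)g+\beta^2v$ we obtain
$$\phi_1(g')\ge\frac{\beta^3}{2L}-\beta^4L\ge\beta^4,\qquad\phi_2(g')\ge\frac{\beta}{3L}-\beta^2L\ge\beta^4 .$$
So the rounded copy of $g'$ lies in $T\cap V(y)$, and it sees $y$ by Lemma 12(1). ∎
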